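\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}

\title{The additive complexity of Chebyshev polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 We show that computing the Chebyshev polynomial of degree $n$ takes at least
 $(\frac12-o(1))\log n/\log\log n$ additions and subtractions, even when
 multiplications, divisions, and complex constants are free.
 This is optimal up to a factor $O(\log\log n)$, and it improves the bound of order
 $\sqrt{\log n}$ that comes from fewnomial theory.
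\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}

In 1976, Borodin and Cook~\cite{BC} proved that the number of real zeroes of a real
polynomial is bounded in terms of its \emph{additive complexity}.
This is the least number of additions and subtractions in a program that computes it, the
other arithmetic operations being free.
Using Khovanskii's theory of fewnomials~\cite{Kh}, Grigoriev~\cite{Gr} and
Risler~\cite{Ri} showed that a non-zero polynomial computed with $s$ additions and with
real constants has at most
\begin{equation}\label{Eq:GR}
   2^{O(s^2)}
\end{equation}
distinct real zeroes.
An account of these results is in~\cite[Ch.~12]{BCS}.

The standard test case is the Chebyshev polynomial $T_n$, defined by
$T_n(\cos t)=\cos nt$, which has $n$ distinct real zeroes.
As $T_3=x(4x^2-3)$ and $T_{ab}=T_a\circ T_b$, the polynomial $T_{3^s}$ is computed with
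$s$ subtractions.
For general $n$, the identities $T_{2k}=2T_k^2-1$ and $T_{2k+1}=2T_kT_{k+1}-x$ give a
program with two subtractions for each binary digit of $n$.
Thus the additive complexity $s$ of $T_n$ over the real numbers satisfies
\begin{equation}\label{Eq:gap}
   c\sqrt{\log n}\ \leq\ s\ \leq\ 2\log_2 n+1
\end{equation}
for some constant $c>0$.
We know of no improvement in the order of this lower bound.
Its proof does not apply when the program may use complex constants.

The gap in~\eqref{Eq:gap} is caused by the quadratic exponent in Khovanskii's bound, which
is also present in the sharper fewnomial bound of Bihan and Sottile~\cite{BS07}.
This exponent is believed to be too large (see~\cite{Sharp}), and it is a long-standing
problem whether~\eqref{Eq:GR} may be replaced by $2^{O(s)}$.
Rojas~\cite{Ro} gave a bound of the form $2^{O(s\log s)}$ for the zeroes that lie in a
fixed number field or $p$-adic field.
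This does not help with $T_n$, whose zeroes generate fields of unbounded degree.

We determine the additive complexity of $T_n$ up to a factor $O(\log\log n)$.
From now on, programs may use arbitrary complex constants.

\begin{theorem}\label{T:one}
 If $T_n$ is computed with $s$ additions and subtractions and any number of
 multiplications and divisions, then $n-1\leq(3s+3)^{2s+4}$, and so
\[
   s\ \geq\ \Bigl(\frac12-o(1)\Bigr)\frac{\log n}{\log\log n}\ .
\]
 The same holds for the Legendre, Hermite, and Laguerre polynomials of degree $n$, and for
 the truncated exponential $\sum_{k=0}^n x^k/k!$.
\end{theorem}

The truncated exponential has at most one real zero, so~\eqref{Eq:GR} says nothing about
it.
What these polynomials share is that each is determined by a differential equation of
bounded order and degree.
Let $E$ be a non-zero polynomial with complex coefficients of total degree at most $d$,
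where $d\geq1$.
Call the equation
\begin{equation}\label{Eq:ODE}
   E(x,y,y',\dotsc,y^{(r)})\ =\ 0
\end{equation}
\emph{rigid} if, up to constant factors, it has at most countably many solutions
in $\C(x)$.

\begin{theorem}\label{T:two}
 Suppose that a non-zero rational function $f\in\C(x)$ is computed with $s$ additions and
 subtractions, and satisfies a rigid equation~\eqref{Eq:ODE}.
 Then the number of distinct zeroes and poles of $f$ in $\C^\times$ is at most
\[
   \bigl(d(r+1)(s+1)^2\bigr)^{s+2}\,.
\]
\end{theorem}

For fixed $d$ and $r$ this bound is $2^{O(s\log s)}$.
It counts all complex zeroes, and it does not depend upon the coefficients of $E$.
Rigidity cannot be dropped, as $x^n-1$ needs one subtraction and satisfies $xy'=n(y+1)$,
and the polynomials $T_{3^s}$ show that exponential growth in $s$ is unavoidable.
We do not know if the factor $\log s$ in the exponent can be removed, and we do not
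improve~\eqref{Eq:GR} for arbitrary polynomials.

The proof views a program with $s$ additions as a trajectory of a polynomial vector field
on $\C^{s+2}$.
As in Khovanskii's Pfaffian chains, the exponents in the program become coefficients of
the vector field, whose degree depends only upon $s$.
The trajectories that solve~\eqref{Eq:ODE} sweep out an algebraic set, and rigidity forces
a component of this set to have large degree when $f$ has many zeroes.

The main point is then to bound the degree of that component.
It is cut out by infinitely many equations, the successive derivatives of one polynomial
along the vector field.
Degree bounds for sets of this kind are due to Hrushovski and Pillay~\cite{HP} and to
Binyamini~\cite{Bi}.
For us, everything depends upon how the bound grows with the dimension.
For instance, Gabrielov's multiplicity estimate~\cite{Ga} followed by B\'ezout's Theorem
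gives an exponent that is quadratic in the dimension, which would not
improve~\eqref{Eq:gap}.
We show that a component of codimension $c$ obeys the B\'ezout bound of the first $c$
equations, even though these need not meet properly along it.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vector fields for programs with few additions}

Suppose that $f\in\C(x)$ is non-zero and is computed from $x$ and constants with at most
$s$ additions and subtractions.
We may discard any addition in which an operand or the result is zero.
Every other non-zero value in the program is a constant times a Laurent monomial in $x$
and the results of earlier additions.
As our bounds increase with $s$, we may thus assume that there are non-zero rational
functions $g_0=x,g_1,\dotsc,g_s$ with
\begin{equation}\label{Eq:program}
 \begin{aligned}
   g_j\ &=\ a_j\prod_{i<j}g_i^{\alpha_{j,i}}\ +\ b_j\prod_{i<j}g_i^{\beta_{j,i}}
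    \qquad\mbox{for } j=1,\dotsc,s\,,\\
   f\ &=\ a\prod_{i\leq s}g_i^{\gamma_i}\,.
 \end{aligned}
\end{equation}
Here the \emph{constants} $a,a_j,b_j$ lie in $\C^\times$ and the \emph{exponents}
$\alpha_{j,i},\beta_{j,i},\gamma_i$ are integers.
We fix the exponents, and a \emph{program} will mean any choice of constants for which no
$g_j$ is zero.
We call $f$ its \emph{output}.

\subsection{Reduction to a vector field}

Let $A:=\C[X,Y,Z_1,\dotsc,Z_s]$.
Set $\lambda_0:=1$, and define
\[
  \lambda_j\ :=\ Z_j\sum_{i<j}\alpha_{j,i}\lambda_i+(1-Z_j)\sum_{i<j}\beta_{j,i}\lambda_i
  \qquad\mbox{and}\qquad
  \Lambda\ :=\ \sum_{i\leq s}\gamma_i\lambda_i\,.
\]
Then $\lambda_j$ is a polynomial in $Z_1,\dotsc,Z_j$ of degree at most $j$, and
$\deg\Lambda\leq s$.
Let $\partial$ be the $\C$-linear derivation of $A$ with
\begin{equation}\label{Eq:field}
  \partial X=X\,,\qquad \partial Y=Y\Lambda\,,\qquad
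  \partial Z_j=Z_j(1-Z_j)\sum_{i<j}(\alpha_{j,i}-\beta_{j,i})\lambda_i\,.
\end{equation}
These polynomials have degree at most $s+1$, so $\partial$ raises degrees by at most $s$,
whatever the exponents are.

Write $D:=x\frac{d}{dx}$.
Given a program with output $f$, let $u_j$ be the first summand of $g_j$
in~\eqref{Eq:program} and set $\theta_j:=u_j/g_j$.
Neither $\theta_j$ nor $1-\theta_j$ is the zero function.
Let $\varphi\colon A\to\C(x)$ be the homomorphism with
\[
  \varphi(X)=x\,,\qquad \varphi(Y)=f\,,\qquad \varphi(Z_j)=\theta_j\,.
\]
Finally, let $\calM\subset\C^{s+2}$ be the complement of the hyperplanes $X=0$, $Y=0$,
$Z_j=0$, and $Z_j=1$, for $j=1,\dotsc,s$.

\begin{lemma}\label{L:trajectory}
 Programs are trajectories of $\partial$, and they fill $\calM$, in the following sense.
\begin{enumerate}
 \item For every program, $\varphi\circ\partial=D\circ\varphi$ and
       $\varphi(\Lambda)=Df/f$.
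 \item For every $p=(x_0,y_0,z_1,\dotsc,z_s)\in\calM$ there is a program whose
       homomorphism $\varphi_p$ has this property: for all $G\in A$, the function
       $\varphi_p(G)$ is regular at $x_0$ with value $G(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
 We show by induction that $Dg_j/g_j=\varphi(\lambda_j)$.
 This is clear for $j=0$.
 The two summands of $g_j$ are $\theta_jg_j$ and $(1-\theta_j)g_j$, so
\[
  \frac{Dg_j}{g_j}\ =\ \theta_j\sum_{i<j}\alpha_{j,i}\varphi(\lambda_i)
     +(1-\theta_j)\sum_{i<j}\beta_{j,i}\varphi(\lambda_i)\ =\ \varphi(\lambda_j)\,.
\]
 It follows that $Df/f=\varphi(\Lambda)$, and that
\[
  \frac{D\theta_j}{\theta_j}\ =\ \frac{Du_j}{u_j}-\frac{Dg_j}{g_j}
   \ =\ (1-\theta_j)\sum_{i<j}(\alpha_{j,i}-\beta_{j,i})\varphi(\lambda_i)\,.
\]
 By~\eqref{Eq:field}, $\varphi\circ\partial$ and $D\circ\varphi$ agree on the variables,
 which proves (1).

 For (2), take the non-zero constants
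\[
  a_j:=z_jx_0^{-\alpha_{j,0}}\,,\qquad b_j:=(1-z_j)x_0^{-\beta_{j,0}}\,,\qquad
  a:=y_0x_0^{-\gamma_0}\,.
\]
 By induction, each $g_j$ with $j\geq1$ is regular at $x_0$ and has value $1$ there.
 So these constants give a program, and $\theta_j$ and $f$ are regular at $x_0$ with
 $\theta_j(x_0)=z_j$ and $f(x_0)=y_0$.
\end{proof}

We next write the equation~\eqref{Eq:ODE} in these coordinates.
Set $Y_0:=Y$ and $Y_k:=\partial(\partial-1)\dotsb(\partial-k+1)Y$.
Then $\deg Y_k\leq 1+ks$, and $\varphi(Y_k)=x^kf^{(k)}$ by Lemma~\ref{L:trajectory}(1).
The expression
\[
  R\ :=\ X^{rd}\,E\bigl(X,\,Y_0,\,Y_1/X,\dotsc,Y_r/X^r\bigr)
\]
is a polynomial of degree at most $rd+d(1+rs)\leq d(r+1)(s+1)$.
For every program, with output $f$, we have
\begin{equation}\label{Eq:phiR}
  \varphi(R)\ =\ x^{rd}E(x,f,f',\dotsc,f^{(r)})\,.
\end{equation}
Also, for $j=0,\dotsc,s$,
\begin{equation}\label{Eq:degrees}
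  \deg\partial^jR\ \leq\ d(r+1)(s+1)+s^2\ \leq\ \Delta\ :=\ d(r+1)(s+1)^2\,.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorems~\ref{T:one} and~\ref{T:two}}

Both theorems rest on the following bound, which holds for any polynomial vector field.
The degree of an affine variety is that of its projective closure.

\begin{theorem}\label{T:Bezout}
 Let $\partial$ be a $\C$-linear derivation of a polynomial ring $A$ in $m$ variables
 over $\C$, let $R\in A$, and let $d_0,d_1,\dotsc$ be positive integers with
 $\deg\partial^jR\leq d_j$.
 If $V$ is an irreducible component of codimension $c$ of the set
\[
   \{p\in\C^m\mid (\partial^jR)(p)=0\ \mbox{ for all } j\geq0\}\,,
\]
 then $\deg V\leq d_0d_1\dotsb d_{c-1}$.
\end{theorem}

\begin{proof}[Proof of Theorem~$\ref{T:two}$]
 Let $N$ be the number of distinct zeroes and poles of $f$ in $\C^\times$.
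 We may assume that $N\geq1$.
 The rational function $h:=Df/f$ has simple poles at these $N$ points and is regular at
 all other points of the projective line, including $0$ and $\infty$.
 Thus $h$ has degree $N$.
 Write $h=P/Q$ in lowest terms.

 Take a program~\eqref{Eq:program} with output $f$, and let $\varphi$ be its homomorphism.
 By~\eqref{Eq:phiR} and Lemma~\ref{L:trajectory}(1), the prime ideal $\ker\varphi$
 contains the ideal $I$ generated by all $\partial^jR$.
 Choose a prime $\frakp\subset\ker\varphi$ that is minimal over $I$, and let
 $V\subset\C^{s+2}$ be its variety.
 Then $V$ contains the curve
\begin{equation}\label{Eq:curve}
   x\ \longmapsto\ (x,f(x),\theta_1(x),\dotsc,\theta_s(x))\,,
\end{equation}
 so it meets $\calM$ and has codimension at most $s+1$.
 By Theorem~\ref{T:Bezout} and~\eqref{Eq:degrees},
\begin{equation}\label{Eq:degV}
   \deg V\ \leq\ \Delta^{s+1}\,.
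\end{equation}

 We claim that
\begin{equation}\label{Eq:claim}
   Q(X)\Lambda-P(X)\ \in\ \frakp\,.
\end{equation}
 By rigidity, the functions $Dg/g$, for $g$ a non-zero rational solution
 of~\eqref{Eq:ODE}, form a countable set.
 Write them in lowest terms as $P_\nu/Q_\nu$.
 Let $p\in V\cap\calM$ have first coordinate $x_0$, and let $\varphi_p$ be given by
 Lemma~\ref{L:trajectory}(2).
 For every $j\geq0$, the function $D^j\varphi_p(R)=\varphi_p(\partial^jR)$ takes the value
 $(\partial^jR)(p)=0$ at $x_0$.
 Since $x_0\neq0$, all Taylor coefficients of $\varphi_p(R)$ at $x_0$ vanish, and so
 $\varphi_p(R)=0$.
 By~\eqref{Eq:phiR}, the output of this program is a non-zero rational solution
 of~\eqref{Eq:ODE}.
 Hence $\varphi_p(\Lambda)=P_\nu/Q_\nu$ for some $\nu$, and evaluating at $x_0$ shows that
 $Q_\nu(X)\Lambda-P_\nu(X)$ vanishes at $p$.

 Thus $V$ is covered by its proper closed subset $V\smallsetminus\calM$ and by the zero
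 sets of these countably many polynomials.
 An irreducible complex variety is not a countable union of proper closed subsets, so one
 polynomial $Q_\nu(X)\Lambda-P_\nu(X)$ lies in $\frakp$.
 Applying $\varphi$ to it gives $P_\nu/Q_\nu=h$, which proves~\eqref{Eq:claim}.

 Now let $w\in\C$ be general.
 The equation $h(x)=w$ has $N$ distinct solutions $x_1,\dotsc,x_N$, and the
 map~\eqref{Eq:curve} is defined at each.
 Their images lie in
\[
   W\ :=\ V\cap\{\Lambda=w\}\,.
\]
 By~\eqref{Eq:claim}, the non-zero polynomial $wQ(X)-P(X)$ vanishes on $W$, so $X$ is
 constant on each irreducible component of $W$.
 As $X$ takes the values $x_1,\dotsc,x_N$ on $W$, there are at least $N$ components.
 B\'ezout's Theorem and~\eqref{Eq:degV} give
\[
   N\ \leq\ \deg\Lambda\cdot\deg V\ \leq\ s\,\Delta^{s+1}\ \leq\ \Delta^{s+2}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:one}$]
 Let $f$ be one of the five polynomials.
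 It has $n$ distinct zeroes.
 This is classical for the orthogonal polynomials, and for the truncated exponential it
 follows from $f-f'=x^n/n!$ and $f(0)=1$.
 Moreover, $f$ satisfies the equation in the following table.
\[
 \begin{array}{l|l|c}
   f&\mbox{equation}&\omega\\\hline
   \mbox{Chebyshev}&(1-x^2)y''-xy'+n^2y=0& x/(1-x^2)\\
   \mbox{Legendre}&(1-x^2)y''-2xy'+n(n+1)y=0& 2x/(1-x^2)\\
   \mbox{Hermite}&y''-2xy'+2ny=0& 2x\\
   \mbox{Laguerre}&xy''+(1-x)y'+ny=0& 1-1/x\\
   \mbox{exponential}&xy''-(x+n)y'+ny=0& 1+n/x
 \end{array}
\]
 Suppose that $g$ is a rational solution that is not a multiple of $f$.
 Then the Wronskian $J:=fg'-f'g$ is a non-zero rational function with $J'/J=\omega$.
 The logarithmic derivative of a rational function has integer residues and vanishes at
 infinity, and this excludes every case but that of Legendre.
 There $J=C/(1-x^2)$ with $C\neq0$, and $f(1)=1$.
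 So $(g/f)'=J/f^2$ has a simple pole at $1$, which is impossible for the derivative of a
 rational function.

 All five equations are therefore rigid.
 Theorem~\ref{T:two} with $r=2$ and $d=3$ gives $n-1\leq(9(s+1)^2)^{s+2}$, and the
 asymptotic bound follows by taking logarithms.
\end{proof}

\begin{remark}
 Theorem~\ref{T:Bezout} is not an instance of B\'ezout's Theorem.
 Take $\partial=\partial/\partial z_1$ and $R=(z_2+z_1z_3)^k$ on $\C^3$.
 Then $V$ is the line $z_2=z_3=0$, but the first $k$ equations all vanish on a surface
 that contains $V$.
\end{remark}

Three lemmas go into the proof of Theorem~\ref{T:Bezout}, whose notation we now adopt.
Write $R_j:=\partial^jR$, let $I$ be the ideal generated by all the $R_j$, and let
$\frakp$ be the ideal of $V$.
Then $\partial I\subset I$, and $\frakp$ is a prime of height $c$ that is minimal over
$I$.
The case $c=0$ is trivial, so we assume that $c\geq1$.
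For $e=(e_0,\dotsc,e_{c-1})\in\N^c$, set
\[
  R^e:=R_0^{e_0}\dotsb R_{c-1}^{e_{c-1}}\,,\qquad |e|:=\sum_j e_j\,,\qquad
  \|e\|:=\sum_j d_je_j\,.
\]
The first lemma is a standard fact of differential algebra (see~\cite{Ka}).

\begin{lemma}\label{L:stable}
 Let $\partial$ be a derivation of a commutative $\Q$-algebra $B$.
 If an ideal of $B$ is stable under $\partial$, then so is every prime that is minimal
 over it.
\end{lemma}

The second implies that $R_0,\dotsc,R_{c-1}$ are analytically independent at $\frakp$, in
the sense of Northcott and Rees~\cite{NR}.
It is our substitute for their meeting properly along $V$.

\begin{lemma}\label{L:independent}
 Let $k\geq0$.
 If $G_e\in A$ and $\sum_{|e|=k}G_eR^e\in I^{k+1}$, then every $G_e$ lies in $\frakp$.
\end{lemma}

Let $H(L)$ be the dimension of the image in $A/\frakp$ of the polynomials of degree at
most $L$, with $H(L)=0$ for $L<0$.

\begin{lemma}\label{L:Hilbert}
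 For every $L\geq0$,\quad
 ${\displaystyle \sum_{e\in\N^c}H(L-\|e\|)\ \leq\ \binom{L+m}{m}}$.
\end{lemma}

\begin{proof}[Proof of Theorem~$\ref{T:Bezout}$]
 Multiply the inequality of Lemma~\ref{L:Hilbert} by $\tau^L$, where $0<\tau<1$, and sum
 over $L$.
 This gives
\[
   \Bigl(\sum_{L\geq0}H(L)\tau^L\Bigr)\prod_{j=0}^{c-1}\frac{1}{1-\tau^{d_j}}
   \ \leq\ \frac{1}{(1-\tau)^{m+1}}\,,
\]
 which we rewrite as
\[
   (1-\tau)^{m-c+1}\sum_{L\geq0}H(L)\tau^L\ \leq\
   \prod_{j=0}^{c-1}\frac{1-\tau^{d_j}}{1-\tau}\ .
\]
 For large $L$, the function $H(L)$ is a polynomial with leading term
 $\deg V\cdot L^{m-c}/(m-c)!$.
 So as $\tau\to1$ the left side tends to $\deg V$, while the right side tends to
 $d_0\dotsb d_{c-1}$.
\end{proof}

This count is an elementary version of the degree bound for distinguished varieties in
intersection theory~\cite[\S12.3]{Fu},~\cite{EL}.
It remains to prove the three lemmas.

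\subsection{Proof of Lemma~\ref{L:stable}}

Let $\frakq$ be a prime that is minimal over a stable ideal $J$, and let $b\in\frakq$.
The derivation extends to the local ring $B_\frakq$, in which $JB_\frakq$ is stable and
has radical $\frakq B_\frakq$.
So $b^k\in JB_\frakq$ for some $k\geq1$, and then $\partial^k(b^k)\in\frakq B_\frakq$.
By the Leibniz rule, $\partial^k(b^k)\equiv k!\,(\partial b)^k$ modulo $b$.
Hence $(\partial b)^k\in\frakq$, and so $\partial b\in\frakq$.\qed

\subsection{Proof of Lemma~\ref{L:independent}}

Let $\calO:=A_\frakp$, with maximal ideal $\frakm$ and residue field $\kappa$.
This local ring has dimension $c$, and $J:=I\calO$ is $\frakm$-primary.
Consider the fiber cone
\[
   F\ :=\ \bigoplus_{k\geq0}J^k/\frakm J^k\,.
\]
It is a finitely generated $\kappa$-algebra, and it is generated by the classes
$\rho_j\in J/\frakm J$ of the $R_j$, for $j\geq0$.
The graded ring $\bigoplus_k J^k/J^{k+1}$ has dimension
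$\dim\calO=c$~\cite[Th.~13.9]{Ma}, and $F$ is its quotient by the nilpotent ideal
generated by $\frakm/J$.
Thus $\dim F=c$.

By Lemma~\ref{L:stable}, $\frakp$ is stable under $\partial$.
Therefore so are $\frakm$, $J^k$, and $\frakm J^k$, and $\partial$ induces a derivation of
$F$ with
\[
   \partial\kappa\subset\kappa\qquad\mbox{and}\qquad\partial\rho_j=\rho_{j+1}\,.
\]
Choose a minimal prime $\frakq$ of $F$ with $\dim F/\frakq=c$.
Lemma~\ref{L:stable}, applied to the zero ideal of $F$, shows that $\frakq$ is stable.
So $\partial$ acts on the fraction field $K$ of $F/\frakq$, which has transcendence degree
$c$ over $\kappa$.
We keep the names $\rho_j$ for the images in $K$, and set
$K_j:=\kappa(\rho_0,\dotsc,\rho_{j-1})$.
Then $K$ is the union of the $K_j$, and $\partial K_j\subset K_{j+1}$.

Suppose that $\rho_j$ is algebraic over $K_j$ for some $j<c$, with minimal polynomial
$M=\sum_i b_iT^i$.
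Differentiating $M(\rho_j)=0$ gives
\[
   M'(\rho_j)\,\rho_{j+1}\ =\ -\sum_i(\partial b_i)\rho_j^i\ \in\ K_{j+1}\,.
\]
As the characteristic is zero, $M'(\rho_j)\neq0$, and so $\rho_{j+1}\in K_{j+1}$.
Then $K_{j+1}$ is stable under $\partial$, so it contains every $\rho_i$ and equals $K$.
But its transcendence degree over $\kappa$ is at most $j<c$, a contradiction.

Thus $\rho_0,\dotsc,\rho_{c-1}$ are algebraically independent over $\kappa$ in $K$, and
hence also in $F$.
Since $J^{k+1}\subset\frakm J^k$, the hypothesis of the lemma gives the relation
$\sum_{|e|=k}\overline{G_e}\,\rho^e=0$ in $F$, where $\overline{G_e}$ is the image of
$G_e$ in $\kappa$.
Therefore every $\overline{G_e}$ is zero, that is, $G_e\in\frakp$.\qed

\subsection{Proof of Lemma~\ref{L:Hilbert}}

Fix a monomial order that refines the degree, and let $\mathcal{B}$ be the set of
monomials outside the initial ideal of $\frakp$.
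These are linearly independent modulo $\frakp$, and exactly $H(L)$ of them have degree at
most $L$.

We claim that the products $bR^e$, for $b\in\mathcal{B}$ and $e\in\N^c$, are linearly
independent over $\C$.
A non-trivial relation among them has the form $\sum_eG_eR^e=0$, where each $G_e$ is a
linear combination of $\mathcal{B}$ and not all are zero.
Let $k$ be the least value of $|e|$ with $G_e\neq0$.
Then
\[
   \sum_{|e|=k}G_eR^e\ =\ -\sum_{|e|>k}G_eR^e\ \in\ I^{k+1}\,.
\]
By Lemma~\ref{L:independent}, each $G_e$ with $|e|=k$ lies in $\frakp$, and is therefore
zero.
This contradicts the choice of $k$ and proves the claim.

The product $bR^e$ has degree at most $\deg b+\|e\|$.
So at least $\sum_eH(L-\|e\|)$ of these products lie in the space of polynomials of degree
at most $L$, which has dimension $\binom{L+m}{m}$.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
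\end{document}
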